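# Compact 7-manifolds with closed torsion and holonomy G₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many compact simply connected 7-manifolds carrying a metric connection with closed, nonzero, skew torsion and holonomy exactly $G_2$. They solve the heterotic $G_2$ system at $\alpha'=0$, so they are fixed points of the $G_2$-anomaly flow and gradient generalized Ricci solitons. We also construct compact simply connected strong HKT 8-manifolds with every positive second Betti number.

## 1. Introduction

Let $\varphi$ be a $G_2$-structure, $\psi=*\varphi$, and $f$ a function. The heterotic $G_2$ system at $\alpha'=0$ is
$$d(e^{-2f}\psi)=0,\qquad dH=0,\qquad\text{where } H=-e^{2f}*d(e^{-2f}\varphi)+\tfrac76\tau_0\varphi. \tag{1}$$
Here $H$ is the torsion of the unique connection $\nabla^+$ with skew torsion preserving $\varphi$ [FI]. When $dH=0$ one speaks of a *strong $G_2$-structure with torsion*.

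The solutions of (1) are the fixed points of the $G_2$-anomaly flow [AMP]. Karigiannis, Picard and Suan [KPS] study that flow as a way to produce generalized Ricci solitons. For $H=0$, compact solutions with holonomy $G_2$ are due to Joyce [J]. This paper settles the corresponding existence problem for $H\ne0$.

**Previous results.** The known compact strong $G_2$-structures with $H\neq0$ live on the following spaces and their quotients:

- $S^3\times T^4$, $S^3\times K3$ and $S^3\times S^3\times S^1$ [FMR, FF1];
- products of a circle with a Bismut–Hermitian–Einstein threefold (see [BCFM] for the recent examples).

All are locally Riemannian products, and all have a $\nabla^+$-parallel vector field on a finite cover. The first complete examples that are not locally products were found by Fino and Fowdar in November 2026 [FF2]; they are noncompact. In dimension eight, the only known compact simply connected strong HKT manifold that is not hyperkähler was $SU(3)$ [BS].

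**Theorem A.** *For every $j\ge1$ there is a compact simply connected 7-manifold with $b_2=4j+1$ carrying a solution of (1) with*
$$H\neq0,\qquad \mathrm{Hol}(\nabla^+)=G_2 .$$
*Its metric is not locally a Riemannian product.*

The starting point is an existence theorem over four-dimensional orbifolds. Write $Q$ for the $Q$-curvature.

**Theorem B.** *Let $B$ be a compact connected oriented conformal 4-orbifold with $W^+=0$ and positive conformal Laplacian. Let $P$ be the $SO(3)$ frame bundle of $\Lambda^+B$.*

1. *If $\int Q=0$, then $P$ carries a solution of (1) with $H\ne0$ and holonomy in $SU(2)$.*
2. *If $\int Q>0$, then every circle bundle over $P$ with nonzero real Euler class carries a strong HKT structure.*

**Corollary C.** *For every $k\geq1$ there is a compact simply connected solution of (1) with $b_2=4k$ and holonomy in $SU(2)$. For every $b\ge1$ there is a compact simply connected strong HKT 8-manifold with $H\ne0$ and $b_2=b$.*

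**Method.** The local ansatz behind Theorem B is known [BGP, BFGV, Pa]. We observe that its Bianchi identity prescribes the $Q$-curvature, and we solve that equation with positive scalar curvature (§3).

For Theorem A we take $B$ to be a compactified Gibbons–Hawking space. We divide the resulting 8-manifold by a circle, using a special case of Courant reduction [BCG]. The quotient is an equivariantly rigid 7-orbifold with one circle of $\mathbb C^3/\mathbb Z_3$ singularities (§§4–5). We resolve this circle as in Joyce's construction, and cancel the one obstruction by varying the class of $H$ (§6). The exceptional $\mathbb{CP}^2$ then forces full holonomy (§7).

## 2. Preliminaries

Our Laplacian is $\Delta=\operatorname{div}\operatorname{grad}$. We identify a 2-form $\beta$ with a skew endomorphism by $\beta(X,Y)=g(\beta X,Y)$. A subscript $f$ on an adjoint means that it is taken with respect to $e^{-2f}dv$. We use Bryant's orientation convention for $\varphi$. The opposite one, used in [KPS], only changes the signs of $H$ and $\tau_0$ in (1).

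Given $(g,H)$, set $g(\nabla^\pm_XY,Z)=g(\nabla_XY,Z)\pm\frac12H(X,Y,Z)$. Then $\nabla^-_XY=\nabla^+_YX+[X,Y]$. A vector field $v$ is $\nabla^\pm$-parallel exactly when it is Killing and $dv^\flat=\pm\iota_vH$. If $\nabla^+v=0$, then on tensors
$$\nabla^-_v=\mathcal L_v,\qquad \nabla^+_v=\mathcal L_v+\iota_vH. \tag{2}$$
If $dH=0$, then $R^-(X,Y,Z,W)=R^+(Z,W,X,Y)$ [Bi].

In dimension seven we use real spinors, with $v\cdot v=-|v|^2$. A $G_2$-structure corresponds to a unit spinor $\epsilon$ by $\langle\sigma,\varphi\rangle=\langle\sigma\cdot\epsilon,\epsilon\rangle$ for 3-forms $\sigma$. The spinor bundle is $\mathbb R\epsilon\oplus TM\cdot\epsilon$. The algebra $\mathfrak g_2$ consists of the 2-forms annihilating $\epsilon$, equivalently those orthogonal to all $\iota_v\varphi$.

On spinors $\nabla^+_X=\nabla_X+\frac14\iota_XH$. Let $D$ be the Riemannian Dirac operator, and put $\mathcal D=D+\frac14H$. This operator is self-adjoint. When twisted by a connection $A$, it satisfies [Bi, AF]
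$$\mathcal D_A^2=\nabla^{+*}\nabla^++\tfrac14\mathrm{scal}-\tfrac18|H|^2+\tfrac14dH+F_A. \tag{3}$$

Suppose $\nabla^+\epsilon=0$, and put $\zeta=e^{-f}\epsilon$. Then $\mathcal D\zeta=-(df+\frac12H)\cdot\zeta$. By [FI], $\mathcal D\zeta=m\zeta$ holds exactly when $d(e^{-2f}\psi)=0$ and $\langle H,\varphi\rangle=-2m$. In that case $H$ is the form in (1), and
$$d(e^{-2f}\varphi)=-e^{-2f}(2m\,\psi+*H). \tag{4}$$
So to solve (1) it suffices to solve
$$dH=0,\qquad\nabla^+\epsilon=0,\qquad\mathcal D\zeta=m\zeta\quad(m\in\mathbb R). \tag{5}$$
For a solution of (5), applying (3) to $\zeta$ identifies the potential in (3). This gives
$$e^{f}(\mathcal D^2-m^2)e^{-f}=\nabla^{+*}_f\nabla^+ . \tag{6}$$

## 3. Solutions from anti-self-dual orbifolds

Let $\gamma$ be a metric on a 4-orbifold, with scalar curvature $s$ and trace-free Ricci tensor $E$. Put
$$Q=\tfrac16\left(-\Delta s+\tfrac14s^2-3|E|^2\right).$$
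For $\hat\gamma=e^{2w}\gamma$ we have $e^{4w}\hat Q=Q+\mathsf Pw$ and $e^{2w}\hat s=s-6\Delta w-6|\nabla w|^2$. Here $\mathsf P=\Delta^2+\cdots$ is the Paneitz operator, which is self-adjoint and annihilates constants.

**Lemma 1.** *Let $B$ be compact and connected, with positive conformal Laplacian. Let $q\ge0$ be a smooth density with $\int q=\int Q\,dv$. Up to scale, there is a unique metric in the conformal class with $Q\,dv=q$. It has positive scalar curvature.*

*Proof.* Fix $\gamma$ and regard $q$ as a function. Let $\mathcal C$ be the set of $w\in W^{1,2}$ of mean zero such that $s-6\Delta w-6|\nabla w|^2\ge0$ as a distribution. This set is closed and convex. It is bounded because $6\int|\nabla w|^2\le\int s$. So it is weakly compact.

Let $\mathsf G_p>0$ be the Green function of the conformal Laplacian with pole at a regular point $p$. The metric $\mathsf G_p^2\gamma$ is scalar-flat and $|\nabla\log \mathsf G_p|=O(1/d(p,\cdot))$. Hence $\log \mathsf G_p$ minus its mean lies in $\mathcal C$. A local computation of Hang and Yang [HY] gives
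$$\mathsf P\log \mathsf G_p+Q=16\pi^2\delta_p-\tfrac12\big|\mathrm{Ric}(\mathsf G_p^2\gamma)\big|_\gamma^2. \tag{7}$$

Suppose $q\notin Q+\mathsf P\mathcal C$. By Hahn–Banach there are a smooth function $y$ and $\delta>0$ with
$$\int y\,(Q+\mathsf Pw)\ge\int yq+\delta\qquad\text{for all }w\in\mathcal C.$$
Since $\int q=\int Q$, we may add a constant to $y$ and assume $\min y=0$. Then (7) gives $16\pi^2y(p)\ge\delta$ at every regular point, a contradiction.

So $Q+\mathsf Pw=q$ for some $w\in\mathcal C$, and $w$ is smooth by elliptic regularity. The new metric has $s\ge0$ and $\Delta s\le s^2/4$. By the strong maximum principle, $s>0$ or $s\equiv0$. Positivity of the conformal Laplacian excludes $s\equiv0$.

For uniqueness, let $\gamma$ be this solution and $e^{2w}\gamma$ another. Then $e^{2tw}\gamma$ is a solution for all $t\in\mathbb R$. By the same maximum principle, the set of $t$ for which it has positive scalar curvature is open and closed. Thus $6t^2\int|\nabla w|^2<\int s$ for all $t$, and $w$ is constant. ∎

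Now let $W^+=0$ and $s>0$. The bundle $P$ carries tautological self-dual forms $\omega_1,\omega_2,\omega_3$, whose endomorphisms satisfy $I_a^2=-1$ and $I_1I_2=I_3$. It also carries the Levi-Civita connection forms $\theta_1,\theta_2,\theta_3$. For cyclic $(a,b,c)$,
$$d\omega_a=-\theta_b\wedge\omega_c+\theta_c\wedge\omega_b,\qquad F_a=d\theta_a+\theta_b\wedge\theta_c .$$
The decomposition of the curvature tensor gives $F_a^+=-\frac s{12}\omega_a$ and $\sum|F_a^-|^2=\frac12|E|^2$.

Let $N\to P$ be a circle bundle. Let $\theta_0$ be a nonzero constant multiple of a connection form, such that $F_0=d\theta_0$ is an anti-self-dual form on $B$. Put $u=s/6$, $\Omega_a=u\omega_a$, and
$$g=\sum_{a=0}^3\theta_a^2+u\gamma,\qquad H=\sum_{a=0}^3\theta_a\wedge F_a-\theta_{123}-*_\gamma du. \tag{8}$$
Let $\xi_a$ be dual to $\theta_a$, and let $\mathcal H$ be the horizontal distribution. Omitting $\theta_0$ and $F_0$ gives corresponding data on $P$.

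**Lemma 2.** *On $N$ and on $P$, all the $\theta_a$ and $\Omega_a$ are $\nabla^+$-parallel. Moreover $dH=(Q-|F_0|^2)\,dv_\gamma$ on $N$, and $dH=Q\,dv_\gamma$ on $P$.*

*Proof.* Each $\xi_a$ is Killing with $\iota_{\xi_a}H=d\theta_a$, so it is parallel. Hence $\mathcal H$ is parallel.

Anti-self-dual forms commute with the $I_b$, and $F_a^+=-\frac12\Omega_a$. So (2) gives
$$\nabla^+_{\xi_1}I_2=\mathcal L_{\xi_1}I_2-\tfrac12[I_1,I_2]=I_3-I_3=0.$$
The other vertical derivatives vanish in the same way.

Let $X$ be horizontal, and put $\sigma=\frac12d\log u$. In rescaled orthonormal frames of $\mathcal H$, the connection $\nabla^+_X$ differs from $\nabla^\gamma_X$ by $\sigma\wedge X^\flat-*(\sigma\wedge X^\flat)$. The first term comes from the conformal change and the second from $-*_\gamma du$. Their sum is anti-self-dual, so $\nabla_X^+I_a=0$.

Finally,
$$dH=\sum_{a=0}^3F_a\wedge F_a-\Delta u\,dv_\gamma=\left(\tfrac{s^2}{24}-\tfrac{|E|^2}2-|F_0|^2-\tfrac{\Delta s}6\right)dv_\gamma.\qquad∎$$

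On $P$ we therefore have a parallel $G_2$-structure
$$\varphi_P=\theta_{123}-\sum\theta_a\wedge\Omega_a,\qquad\psi_P=u^2dv_\gamma-\sum\theta_b\wedge\theta_c\wedge\Omega_a.$$
The structure equations give $u^{-1}\psi_P=-d(\sum\theta_a\wedge\omega_a)-2u\,dv_\gamma$, which is closed. They also give $\langle H,\varphi_P\rangle=2$. So, whether or not $H$ is closed,
$$\mathcal D(u^{-1/2}\epsilon)=-u^{-1/2}\epsilon\quad\text{on }P. \tag{9}$$

*Proof of Theorem B.* Part 1 follows from Lemma 1 with $q=0$, Lemma 2 and (9).

For part 2, note that $H^2(P;\mathbb R)=H^2(B;\mathbb R)$. Harmonic 2-forms on $B$ are anti-self-dual by the Weitzenböck formula. Scale the harmonic representative of the Euler class to a form $F_0$ with $\int|F_0|^2=\int Q$. The density $|F_0|^2dv$ is conformally invariant, so Lemmas 1 and 2 give $dH=0$.

The forms $\theta_0\wedge\theta_a+\theta_b\wedge\theta_c+\Omega_a$ define a parallel almost hyperhermitian structure $J_1,J_2,J_3$. Such a $J_a$ is integrable exactly when $H$ has no $(3,0)$ part. For $J_1$, the only term of (8) that could contribute is
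$$-\tfrac12\mathrm{Re}\big[(\theta_2-i\theta_3)\wedge(\Omega_2+i\Omega_3)\big],$$
and this has type $(2,1)+(1,2)$. The same holds for $J_2$ and $J_3$. ∎

*Proof of Corollary C.* Apply LeBrun's hyperbolic ansatz [Le] with $n\ge1$ centres and potential $\mathsf V=k+\sum_i(e^{2r_i}-1)^{-1}$. It gives an anti-self-dual orbifold metric on $n\overline{\mathbb{CP}}{}^2$, with cone angle $2\pi/k$ along a sphere of self-intersection $-n$ [AL].

LeBrun's representative has $s=12/\mathsf V\ge0$, so the conformal Laplacian is positive. The orbifold Gauss–Bonnet and signature formulas [AL] give $\int Q=4\pi^2(4k-n)/k^2$.

The group $\mathbb Z_k$ acts faithfully on $\Lambda^+$, so $P$ is a manifold, with $b_2=n$. The complement of the sphere is simply connected, so $\pi_1(P)$ is generated by a loop in a fibre. This loop is homotopic to $k$ times an orbit, over the sphere, of the lifted circle symmetry. That circle has fixed points over the centres, so $\pi_1(P)=1$.

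For the first claim take $n=4k$. For the second take $n=b+1<4k$ and a primitive Euler class. ∎

## 4. A family of orbifold solutions

### 4.1 The 8-manifold

Fix $j\ge1$ and put $n=4j+1$. Let $p_0=0\in\mathbb R^3$, and let $p_1,\dots,p_{4j}$ be the vertices of a regular polygon centred at $0$. Let $Z$ be the Gibbons–Hawking ALE space with these $n$ centres, oriented so that $\Lambda^+$ is flat. We use the following standard facts.

- $Z$ is simply connected. The spheres over the segments $p_0p_i$ form a basis of $H_2(Z)$.
- The triholomorphic circle action has a generator $K$ of period $2\pi$, with weights $(1,-1)$ at each $p_i$.
- $Z$ has a smooth anti-self-dual orbifold compactification $B=Z\cup\{\infty\}$ [Kr], with a chart $\mathbb C^2/\mathbb Z_n$ at $\infty$. Inversion exchanges $\Lambda^+$ and $\Lambda^-$, so $K$ has weights $(1/n,1/n)$ there.

The conformal factor of the ALE metric is a positive Green function with pole $\infty$. So the conformal Laplacian of $B$ is positive. Formula (7), read in the orbifold chart, gives $\int Q=16\pi^2/n$.

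The polygon has symmetry group $\mathsf D\times\{\pm1\}\subset O(3)$, where $\mathsf D\subset SO(3)$ is dihedral of order $8j$. Let $G$ be the group of lifts of these symmetries to orientation-preserving isometries of $Z$. It acts conformally on $B$.

Call an element of $G$ *even* if it lies over $\mathsf D$, and *odd* otherwise. Even elements fix $K$, and odd elements reverse it. The even subgroup $G_0$ acts through $\mathsf D\subset SO(3)$ on the parallel sections of $\Lambda^+Z$, and on $\Lambda^-_\infty$.

Let $L\to Z$ be the circle bundle to which $K$ lifts with weight $1$ at $p_0$ and weight $0$ at the other $p_i$. It has degree $\pm1$ on each basis sphere, and it extends to an orbibundle on $B$. Localization for its equivariant first Chern class shows that the weight at $\infty$ is $1/n$.

Give $L$ its harmonic connection $\vartheta$, and let $U$ generate the fibre rotation. Let $N=P\times_BL$. This is a manifold, because $\mathbb Z_n$ acts freely on the fibre of $L$. Equip it with the solution (8) from Theorem B, where $\theta_0=\ell\vartheta$ for a constant $\ell>0$.

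Even elements of $G$ preserve $d\vartheta$ and odd ones reverse it. They therefore lift to $N$, preserving or reversing $\theta_0$. By uniqueness in Lemma 1, the lifts preserve $(g,H)$.

Let $\hat G$ be generated by the even lifts, the flow of $\xi_3$, and the odd lifts composed with $\mathrm{diag}(1,-1,-1)\in SO(3)$. Its identity component is the 3-torus generated by $K,U,\xi_3$. Even elements centralize this torus, and odd elements invert it.

### 4.2 An index computation

By (2), $(TN,\nabla^-)$ is the pullback of a connection $A$ on
$$V=TN/(SO(3)\times S^1)\cong TB\oplus\Lambda^+\oplus\mathbb R.$$
By Lemma 2, $R^+$ takes values in $\Lambda^-\mathcal H$. Since $dH=0$, the connection $A$ is anti-self-dual. Let $\mathsf H^i$ denote the cohomology of the elliptic complex
$$\Omega^0(B;V)\xrightarrow{d_A}\Omega^1(B;V)\xrightarrow{d_A^+}\Omega^+(B;V).$$

**Lemma 3.** *We have $(\mathsf H^1)^{G_0}=0$. The space $(\mathsf H^0)^{G_0}$ is spanned by $K'=K-\frac12U$. Moreover $\ell^2=1/j$ and $|K'|^2=1/(4j)$.*

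*Proof.* Since $s>0$, $W^+=0$ and $F_A^+=0$, the Weitzenböck formula gives $\mathsf H^2=0$.

We use the Atiyah–Bott fixed point formula. At an orbifold point, the usual local term is averaged over the lifts to the chart [Ve]. An isolated fixed point with eigenvalues $(x,y)$ on $\mathbb C^2$ contributes
$$\frac{1+xy}{(1-x)(1-y)}\left(2+x+x^{-1}+y+y^{-1}+xy+(xy)^{-1}\right).$$

Fix an element of $G_0$ over a rotation $R\in\mathsf D$ with eigenvalues $1,\varrho^{\pm1}$. Put $c=1+\operatorname{tr}R=2+\varrho+\varrho^{-1}$. Compose this element with a generic $z$ in the circle generated by $K$. The fixed points are then $\infty$ and the $p_i$ fixed by $R$.

The trace on $\mathsf H^0-\mathsf H^1$ is a Laurent polynomial in $z$. Its constant term is the trace on the circle-invariant part. We find it by expanding each local term at $z=0$.

- At a fixed $p_i$, we have $xy=\varrho$ and $x$ is proportional to $z$. The local term tends to $-(1+\varrho)^2/\varrho=-c$.
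- At $\infty$, we have $(x,y)=(wa,w/a)$, with $w$ proportional to $z^{1/n}$ and $a^2=\varrho$. Put $\sigma=a+a^{-1}$, so that $\sigma^2=c$. The local term is
$$(1+\sigma w+\sigma^2w^2+\cdots)(w^{-2}+\sigma w^{-1}+2+\cdots),$$
whose constant term is $2c+2$.

So, as a virtual representation of $\mathsf D$,
$$(\mathsf H^0-\mathsf H^1)^{S^1}=2+2(1+\mathbb R^3)-\Pi\otimes(1+\mathbb R^3),$$
where $\Pi$ is the permutation representation on the centres. There are two orbits of centres. The only invariant in $\Pi\otimes\mathbb R^3$ is the dilation of the polygon. Hence
$$\dim(\mathsf H^0)^{G_0}-\dim(\mathsf H^1)^{G_0}=4-3=1.$$
A parallel section is determined by its value at $p_0$, and $V_{p_0}^{G_0}$ is one-dimensional. So the two dimensions are $1$ and $0$.

The parallel section is a Killing field on $N$ commuting with $SO(3)\times S^1$. It projects to a $G_0$-invariant Killing field of $(B,u\gamma)$. By invariance, this field vanishes at $p_0$, and its derivative there is a multiple of $\nabla K$. So it is a multiple of $K$.

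Subtracting that multiple on $N$ leaves an infinitesimal gauge transformation preserving the $\theta_a$. This is a parallel section of $\Lambda^+\oplus\mathbb R$, so by invariance it is a multiple of $U$. The field $U$ is not $\nabla^-$-parallel, because $F_0\ne0$. So the section can be normalized as $K+\kappa_0U$ for a constant $\kappa_0$.

Its length is constant. Evaluating over $p_1$, $p_0$ and $\infty$ gives
$$\ell^2\kappa_0^2=\ell^2(1+\kappa_0)^2=\ell^2(\tfrac1n+\kappa_0)^2+\tfrac4{n^2}.$$
Thus $\kappa_0=-\frac12$ and $\ell^2=4/(n-1)=1/j$. ∎

### 4.3 Reduction to dimension seven

Define
$$\kappa_-=(j+1)K',\qquad\kappa_+=\tfrac{j-1}2U+\xi_3,\qquad\kappa=\kappa_++\kappa_-=(j+1)K-U+\xi_3.$$
The fields $\kappa_\pm$ commute and satisfy $\nabla^\pm\kappa_\pm=0$. Both have squared length $(j+1)^2/(4j)$.

The field $\kappa$ generates a circle action. Over $Z$ we have $N=L\times SO(3)$, with $K$ and $U$ acting trivially on $SO(3)$. So the action is free there.

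Suppose $\exp(2\pi y\kappa)$ fixes a point over $\infty$. Then one of its lifts to the chart fixes a point. That lift acts on $\mathbb C^2$ by $e^{2\pi i\phi}$, where $n\phi\equiv(j+1)y$ modulo $\mathbb Z$. It rotates the fibre of $L$ through $\phi-y$ turns. It acts on $SO(3)$ by rotations through $2\phi$ turns on the left and $y$ turns on the right.

A fixed point therefore requires $\phi\equiv y$ and $2\phi\equiv\pm y$. The only nontrivial solutions are $\phi\equiv y\equiv\pm\frac13$. They do occur, since $n-(j+1)=3j$. Their fixed set is one 2-torus, tangent to $\xi_0$ and $\xi_3$.

Thus $M=N/S^1$ is a 7-orbifold whose singular set is one circle $\Sigma$, with isotropy $\mathbb Z_3$.

Put $\alpha_\pm=\kappa_\pm^\flat$ and $\mathsf q=\frac12|\kappa|^2=\alpha_\pm(\kappa)>0$. The tensors
$$g_M=g-\frac{\alpha_+\otimes\alpha_-+\alpha_-\otimes\alpha_+}{\mathsf q},\qquad H_M=H-d\left(\frac{\alpha_+\wedge\alpha_-}{\mathsf q}\right)$$
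are basic, because $\iota_\kappa H=d(\alpha_+-\alpha_-)$. Clearly $dH_M=0$. A vector field $X$ on $M$ has unique invariant lifts $X^\pm\in\ker\alpha_\pm$, and both lifts are isometric.

**Lemma 4.** *The connections of $(g_M,H_M)$ satisfy $(\nabla^\pm_XY)^\pm=\nabla^\pm_{X^\mp}Y^\pm$.*

*Proof.* By symmetry it suffices to treat the upper sign. The right side defines a metric connection on $M$, and we compute its torsion.

Put $\mathsf a(X)=\alpha_-(X^+)/\mathsf q$. Then $X^-=X^+-\mathsf a(X)\kappa$, and
$$\nabla^+_\kappa Y^+=\nabla^-_{Y^+}\kappa_+=d\alpha_+(Y^+,\cdot)^\sharp,\qquad[X^+,Y^+]-[X,Y]^+=-\frac{d\alpha_+(X^+,Y^+)}{\mathsf q}\,\kappa .$$
So the torsion is $H-\mathsf a\wedge d\alpha_+$ evaluated on $\ker\alpha_+$. This equals $H_M$. ∎

Let $\xi$ be a unit constant combination of $\xi_0$ and $\xi_3$ orthogonal to $\kappa_+$. Then
$$\ker\alpha_+=\mathbb R\xi\oplus\mathcal W,\qquad\mathcal W=\mathcal H\oplus\langle\xi_1,\xi_2\rangle .$$
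Replacing $\theta_3$ by $\xi^\flat$ in $\varphi_P$ gives a $\nabla^+$-parallel, $\hat G$-invariant $G_2$-form on $\ker\alpha_+$. By Lemma 4 it descends to a parallel $G_2$-structure $\varphi$ on $M$.

The compact group $\Gamma=\hat G/S^1$ preserves $(\varphi,H_M)$. It acts on spinors, fixing $\epsilon$. The field $\xi$ descends to a parallel unit field in the Lie algebra of $\Gamma$, tangent to $\Sigma$. Even elements fix $\xi$ and odd elements reverse it.

**Lemma 5.**

1. *$M\setminus\Sigma$ is simply connected and has $b_2=4j$.*
2. *The isotropy group along $\Sigma$ acts on $\mathcal W\cong\mathbb C^3$ by scalars.*
3. *Every $\Gamma$-invariant Killing field on $M$ vanishes.*
4. *There are an invariant function $f$ and a constant $m\neq0$ solving (5). The invariant part of $\ker(\mathcal D-m)$ is $\mathbb R\zeta$.*

*Proof.* (1) The space $L|_Z$ is simply connected, with $b_2=4j-1$. An orbit of $\kappa$ generates $\pi_1(L|_Z\times SO(3))$. So the quotient is simply connected, with $b_2=4j$. Its complement in $M\setminus\Sigma$ has codimension four.

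(2) A generator fixes $\xi$ and $\varphi$, so it lies in $SU(\mathcal W)$. It has order three and fixes no nonzero vector of $\mathcal W$. Hence it is scalar.

(3) Let $X$ be an invariant Killing field, and let $p\in\Sigma$. The flow of $\xi$ is transitive on $\Sigma$, so the stabilizer of $p$ meets every component of $\Gamma$. The value $X(p)$ is a multiple of $\xi$, and odd elements force it to vanish.

The stabilizer preserves the splitting $\mathcal W=\mathbb C^2\oplus\mathbb C$. Its even part acts irreducibly on $\mathbb C^2=\mathcal H$, because $\mathsf D$ is nonabelian. Thus $\nabla X(p)$ is an imaginary scalar on each summand. Odd elements are antilinear, so $\nabla X(p)=0$. Hence $X=0$.

(4) Let $e^{-f}$ be the ground state of $-\Delta+\frac14\mathrm{scal}-\frac18|H|^2$, with eigenvalue $\Lambda$. By (3), $\ker(\mathcal D^2-\Lambda)$ consists of $e^{-f}$ times the parallel spinors. By part 3, its invariant part is $\mathbb R\zeta$. The operator $\mathcal D$ preserves this line, so $\mathcal D\zeta=m\zeta$ with $m^2=\Lambda$.

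If $m=0$, wedging (4) with $H$ and integrating gives $H=0$. Then $\xi^\flat$ is a nonzero harmonic 1-form, contrary to part 1. ∎

### 4.4 A vanishing theorem

Let $d^-$ be the exterior derivative on $TM$-valued forms defined by $\nabla^-$. The role of the following cohomology group in the deformation theory of (1) goes back to [dLS].

**Proposition 6.** *Let $h\in\Omega^1(M;TM)$ be $\Gamma$-invariant, with $d^-h\in\mathfrak g_2\otimes TM$. Then $h=d^-y$ for some vector field $y$.*

*Proof.* **Transfer to $P$.** Let $V'=(K')^\perp\subset V$. Its pullback to $N$ is $\ker\alpha_-$. Pull $h$ back to a $V'$-valued 1-form on $N$, written as
$$\bar h+h'\xi^\flat+h''\alpha_+,$$
where $\bar h$ vanishes on $\xi_0$ and $\xi_3$. By invariance and (2), the forms $d_A\bar h$ and $d_Ah'$ also vanish on $\xi_0$ and $\xi_3$. By Lemma 4, $d^-h$ is the form
$$d_A\bar h+d_Ah'\wedge\xi^\flat+h'd\xi^\flat+h''d\alpha_+\quad\text{on }\ker\alpha_+.$$

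Both $d\theta_0=F_0$ and $d\theta_3=F_3^--\frac12\Omega_3-\theta_{12}$ lie in $\mathfrak{su}(\mathcal W)\subset\mathfrak g_2$. Therefore the form $\mathsf h=\bar h+h'\theta_3$ on $P$ satisfies $d_A\mathsf h\in\mathfrak g_2\otimes V'$ with respect to $\varphi_P$. It is invariant under $G_0$ and $\xi_3$.

It suffices to show that $\mathsf h=d_Ay$, with $y$ invariant under these groups. For then $h'=\mathcal L_{\xi_3}y=0$ and $\bar h=d_Ay$, and $y$ descends to $M$.

**Vertical components.** Work on $P$, with $e^{2f}=u$ and $\zeta=e^{-f}\epsilon$. After subtracting an invariant exact form, we may assume $d^*_{A,f}\mathsf h=0$. The Clifford identity
$$\mathcal D_A(\mathsf h\cdot\zeta)+\mathsf h\cdot\mathcal D\zeta=(d_A\mathsf h+d_A^*\mathsf h)\cdot\zeta-2\nabla^+_{\mathsf h}\zeta=(d_A\mathsf h+d^*_{A,f}\mathsf h)\cdot\zeta=0,$$
together with (9), gives $(\mathcal D_A^2-1)(\mathsf h\cdot\zeta)=0$.

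Project (3) onto the parallel subbundle spanned by $\epsilon,\xi_1\epsilon,\xi_2\epsilon,\xi_3\epsilon$. Anti-self-dual horizontal forms annihilate this subbundle, so $F_A$ does not contribute. The horizontal 4-form $dH$ acts on it as a scalar. So, as in (6), we obtain $d^*_{A,f}d_A(\mathsf h(\xi_a))=0$.

Each $\mathsf h(\xi_a)$ is therefore a $G_0$-invariant parallel section of $V'$. It vanishes by Lemma 3.

**Horizontal components.** Write $\mathcal L_a=\mathcal L_{\xi_a}$ and $T=\sum_{a=1}^3I_a\mathcal L_a$. For horizontal $\mathsf h$, the condition $d_A\mathsf h\in\mathfrak g_2\otimes V'$ says two things: $T\mathsf h=0$, and the horizontal part of $d_A\mathsf h$ is anti-self-dual.

For cyclic $(a,b,c)$ we have $[\mathcal L_a,\mathcal L_b]=\mathcal L_c$ and $[\mathcal L_a,I_b]=I_c=-[\mathcal L_b,I_a]$. These relations give
$$T^2+T=-\sum\mathcal L_a^2.$$
Hence $\mathcal L_a\mathsf h=0$ for all $a$. So $\mathsf h$ comes from $B$ and satisfies $d_A^+\mathsf h=0$. By Lemma 3 it is exact, and averaging gives an invariant primitive. ∎

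## 5. An elliptic system

### 5.1 Variational identities

For a metric $g$, a closed 3-form $H$, a spinor $\zeta$ and a constant $m$, put
$$\mathcal A=\int\langle(\mathcal D-m)\zeta,\zeta\rangle\,dv,\qquad S_{ij}=\langle e_j\cdot\nabla^+_i\zeta,\zeta\rangle .$$
If $\zeta$ has no zeros, then $S=0$ exactly when $\zeta/|\zeta|$ is $\nabla^+$-parallel.

Identify the spinor bundles of different metrics as in [BG]. For a variation with $\dot H=d\beta$, put
$$h=\dot g-\beta,\qquad\chi=\dot\zeta+\tfrac14(\operatorname{tr}\dot g+\beta)\cdot\zeta .$$
Modulo Clifford multiplication by 1-forms, the metric variation of $\mathcal D$ is $-\frac12\dot g_{ij}\,e_j\cdot\nabla_i^+$, and
$$[\mathcal D,\beta]\equiv d\beta-2\beta_{ij}\,e_j\cdot\nabla_i^+ .$$
Since 1-forms act skew-symmetrically, it follows that for fixed $m$,
$$\dot{\mathcal A}=2\int\langle(\mathcal D-m)\zeta,\chi\rangle-\tfrac12\int h_{ij}S_{ij}. \tag{10}$$

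For a vector field $X$ and a 1-form $\nu$, define
$$\mathcal G(X,\nu)_{ij}=(\mathcal L_Xg-\iota_XH-d\nu)_{ij}=\nabla^+_i(X-\nu)_j+\nabla^-_j(X+\nu)_i. \tag{11}$$
The functional $\mathcal A$ is invariant under diffeomorphisms. So (10) gives
$$\int\langle\mathcal G(X,\nu),S\rangle=4\int\langle(\mathcal D-m)\zeta,\chi_{X,\nu}\rangle \tag{12}$$
for a spinor $\chi_{X,\nu}$ depending smoothly on the data.

Now linearize at a solution of (5). Write $\chi=e^{-f}(v_0+v)\cdot\epsilon$, with $v_0$ a function and $v$ a vector field. Regard $h_{ij}$ as a 1-form in the index $j$, with values in $TM$ in the index $i$. We claim that
$$\big((\mathcal D-m)\zeta\big)^{\displaystyle\cdot}=(\mathcal D-m)\chi-\dot m\zeta\qquad\text{whenever }\mathcal G_f^*h=0, \tag{13}$$
$$e^{2f}\dot S_{ij}=-\nabla_i^+v_j+\tfrac14C(h)_{ij},\qquad\text{where } C(h)_{ij}=\langle(d^-h)_i,\iota_{e_j}\varphi\rangle. \tag{14}$$

To prove (13), polarize (10) and test against a compactly supported spinor $e^{-f}(w_0+w)\cdot\epsilon$. The term containing $h$ becomes $\frac14\int e^{-2f}h_{ij}\nabla^+_iw_j$. By (11), this vanishes when $\mathcal G_f^*h=0$.

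To prove (14), vary the Christoffel symbols to get
$$2g(\dot\nabla^+_ie_j,e_k)=(\nabla^+_ih)_{kj}+(d^-h)_i(e_j,e_k).$$
Use the moving orthonormal frame with $\dot e_j=-\frac12h_{kj}e_k$. In this frame the spin connection varies by $\frac14(d^-h)_i$, and the spinor varies by $\dot\zeta+\frac14\beta\cdot\zeta$. This gives (14).

### 5.2 The system

Fix background data $(g_*,H_*,\zeta_*)$ on a compact space, with $dH_*=0$ and $|\zeta_*|=e^{-f_*}$. The unknown is $\mathbf u=(h,\dot\zeta,X,\nu,k)$, where $h$ is a 2-tensor and $k$ is a function. Put
$$g=g_*+h^{\rm sym},\qquad H=H_*-d(h^{\rm skew}),\qquad\zeta=\zeta_*+\dot\zeta.$$
Consider the first-order system
$$(\mathcal D-m)\zeta=0,\qquad S+|\zeta|^2\mathcal G(X,\nu)=0,\qquad\mathcal G_{f_*}^*h=(0,dk),\qquad d_{f_*}^*\nu=k. \tag{15}$$
The first two equations use $(g,H,\zeta)$, and the last two use the background.

For a solution of (15), identity (12) gives $\int|\zeta|^2|\mathcal G(X,\nu)|^2=0$. Hence $S=0$. So **a solution of (15) with $\zeta$ nowhere zero solves (5).**

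**Lemma 7.** *Linearize (15) at the solution on $M$, allowing $m$ to vary. The $\Gamma$-invariant kernel consists only of the rescalings of $\zeta$.*

*Proof.* The 1-form component of $\mathcal G^*_fh$ is a multiple of $d_f^*h^{\rm skew}$. So the third equation gives $d_f^*dk=0$, and $k$ is constant. The fourth equation then gives $k=0$.

Differentiating (12) gives $\int e^{-2f}|\mathcal G(X,\nu)|^2=0$. Thus $X$ is Killing, so $X=0$ by Lemma 5. Then $d\nu=0=d^*_f\nu$, and $\nu=0$ because $b_1(M)=0$.

By (13) and Lemma 5, $\dot m=0$ and $\chi\in\mathbb R\zeta$. So $v=0$, and (14) gives $C(h)=0$. By Proposition 6, $h=d^-y$, which lies in the image of $\mathcal G$ by (11). Since $\mathcal G^*_fh=0$, we conclude that $h=0$. ∎

### 5.3 Ricci-flat models

On a torsion-free $G_2$-manifold, let $\mathbb L_0$ be the linearization of (15) at $H=0$, $f=0$, $m=0$, with the last equation replaced by $d^*\nu=0$.

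**Lemma 8.** *Suppose $\mathbb L_0\mathbf u=0$. Suppose also that each of $k,\chi,\nu,\operatorname{div}X,X$ must vanish if it is annihilated by $\nabla^*\nabla$. Then all of them vanish, and $h$ is annihilated by the Lichnerowicz Laplacian $\Delta_L$.*

*Proof.* As above $\Delta k=0$, so $k=0$ and both divergences of $h$ vanish. By (13), $D\chi=0$, so $\chi=0$.

We have $C(h)_{ij}=\varphi_{jkl}\nabla_kh_{il}$. Since $\mathrm{Ric}=0$ and $\varphi_{jkl}R_{klpq}=0$, both divergences of $C(h)$ vanish. The second equation of (15) now gives $d^*d\nu=0$ and $\operatorname{div}\mathcal L_Xg=0$.

The first of these gives $\nu=0$. The second gives $\Delta\operatorname{div}X=0$, then $\nabla^*\nabla X=0$, and so $X=0$.

Hence $C(h)=0$, and $\sum h_{ij}\,e_j\cdot\epsilon\otimes e_i$ is annihilated by the twisted Dirac operator. The square of that operator corresponds to $\Delta_L$ [Wa]. ∎

Applied to plane waves on $\mathbb R^7$, the lemma shows that (15) is elliptic.

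The system also has index zero on invariant sections. Indeed, in the variables $(h,\chi,X,\nu,k)$, the operator $\mathbb L_0$ is, up to constant factors in its rows, the Hessian of
$$\mathcal A-\tfrac12\int\langle h,\mathcal G(X,\nu)\rangle+\tfrac12\int\langle\nu,dk\rangle.$$
So, up to equivariant bundle isomorphisms and lower-order terms, the linearization of (15) at any background is self-adjoint.

Let $Y=\mathcal O_{\mathbb{CP}^2}(-3)$ be the resolution of $\mathbb C^3/\mathbb Z_3$, with Calabi's Ricci-flat Kähler metric [Ca, J]. This metric has holonomy $SU(3)$, and it is invariant under $U(3)$ and complex conjugation. It differs from the flat metric by $O(r^{-6})$, with corresponding bounds on derivatives.

Let $b$ be the derivative of its Kähler form with respect to the size of the exceptional divisor. This is a harmonic $(1,1)$-form of order $r^{-6}$. It spans the $L^2$ harmonic 2-forms, and there are no $L^2$ harmonic 3-forms [HHM].

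Put $h^b=b(\cdot,J\cdot)$. Then $\Delta_Lh^b=0$. Integrating by parts with the twisted Dirac operator shows that $h^b$ is divergence-free and $C(h^b)=0$.

Near infinity $b$ has a primitive of order $r^{-5}$. Cutting it off gives a compactly supported closed form $\tau$ with the same symmetries as $b$, and
$$\int_Y\langle\tau,b\rangle=\int_Y|b|^2>0.$$

**Lemma 9.** *On $\mathbb R_x\times Y$, add the term $a\,dx\wedge\tau$ to $\dot H$ in $\mathbb L_0$, where $a\in\mathbb R$. Let $(\mathbf u,a)$ be in the kernel, with $\mathbf u$ independent of $x$, $\mathbf u=O(r^{-1})$ and $\nabla\mathbf u=O(r^{-2})$. Then $a,k,\chi,X,\nu$ vanish, and $h\in\langle b,h^b\rangle$.*

*Proof.* The second equation reads
$$-\nabla_iv_j+\tfrac14C(h)_{ij}+\tfrac a4\langle\iota_{e_i}(dx\wedge\tau),\iota_{e_j}\varphi\rangle+\mathcal G(X,\nu)_{ij}=0.$$
Pair it with $h^b$ and integrate by parts over $Y$. The boundary terms are $O(r^{-2})$, and only $\frac a2\int\langle\tau,b\rangle$ survives. So $a=0$. Lemma 8 now applies, by the maximum principle.

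The components of $h$ involving $dx$ also vanish by the maximum principle. For the rest, use the isomorphism of $SU(3)$-bundles
$$T^*Y\otimes T^*Y\otimes\mathbb C\cong2\Lambda^{1,1}\oplus\Lambda^{2,1}\oplus\Lambda^{1,2},$$
which takes $\Delta_L$ to the Hodge Laplacian. The flat Laplacian in dimension six has no indicial roots in $(-4,0)$. So the resulting harmonic forms lie in $L^2$, and $h\in\langle b,h^b\rangle$. ∎

## 6. Resolving the singular circle

### 6.1 Approximate solutions

Use the normal exponential map at one point of $\Sigma$, followed by the flow of $\xi$. This identifies a neighbourhood of $\Sigma$ with a neighbourhood of $\{z=0\}$ in $(\mathbb R_x\times\mathbb C^3/\mathbb Z_3)/\mathbb Z$, with $\xi=\partial_x$.

The deck group and $\Gamma$ act by maps $(x,z)\mapsto(x+c,Az)$, or by $(x,z)\mapsto(c-x,A\bar z)$ for odd elements. Here $A\in SU(3)$. Replacing $\mathbb C^3/\mathbb Z_3$ by $Y$ therefore gives a smooth compact $\Gamma$-manifold $\hat M$.

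The exceptional set is a connected, co-oriented submanifold of codimension two. Its link has no real cohomology in degree two. By Lemma 5 and the Thom–Gysin sequence, $\hat M$ is simply connected and $b_2(\hat M)=4j+1$.

Put $r=|z|$, and normalize $f=0$ on $\Sigma$. Near $\Sigma$ we have $\varphi=\varphi_{\rm flat}+O(r)$ and $f=O(r)$. The radial homotopy formula gives $H_M=d\beta_0$, with $\beta_0=O(r)$ invariant.

Let $\varphi^Y_t=\varphi_{\rm flat}+O(t^6r^{-6})$ be the product $G_2$-structure on $\mathbb R\times Y$, with $Y$ scaled by a small $t>0$. Put $r_t=t^{6/7}$. Let $\mathsf c$ be a radial cutoff, equal to $0$ for $r\le r_t$ and to $1$ for $r\ge2r_t$. Define
$$\varphi_t=\mathsf c\,\varphi+(1-\mathsf c)\varphi_t^Y,\qquad H_t=d(\mathsf c\beta_0),\qquad f_t=\mathsf cf.$$
These agree with the orbifold data for $r\ge2r_t$. Let $g_t$ and $\epsilon_t$ be the metric and spinor of $\varphi_t$, and put $\zeta_t=e^{-f_t}\epsilon_t$.

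Let $\rho=(t^2+r^2)^{1/2}$ near $\Sigma$, extended so as to be comparable to $1$ elsewhere. Balls of radius a small multiple of $\rho$ have uniformly bounded geometry after rescaling. Let $\|\cdot\|_{l,\delta}$ be the supremum of $\rho^{-\delta}$ times the scale-invariant $C^{l,1/2}$ norm on these balls. Tensors are measured in $g_t$-orthonormal frames.

Let $\eta=dx\wedge\tau$, with $\tau$ transported to the scaled copy of $Y$. This closed form is $\Gamma$-invariant and is supported where $\rho\le Ct$. It has size $t^{-2}$, so $\|\eta\|_{0,-2}$ is comparable to $1$.

### 6.2 The equation

We solve (15) for $\Gamma$-invariant $\mathbf u$, with background $(g_t,H_t,\zeta_t)$. We add two real unknowns $a$ and $\dot m$, replacing $H$ by $H+a\eta$ and $m$ by $m+\dot m$. We also add two linear conditions:
$$\int_{\mathcal K}\langle\dot\zeta,\zeta_t\rangle=0,\qquad t\cdot\operatorname*{avg}_{\{r\le t\}}\langle h,h^b\rangle=0. \tag{16}$$
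Here $\mathcal K$ is a fixed invariant open set away from $\Sigma$, and $h^b$ is scaled to have size of order one on $\{r\le t\}$.

Write the whole system as $\mathcal F_t(\mathbf x)=0$, with $\mathbf x=(\mathbf u,a,\dot m)$ and
$$\|\mathbf x\|=\|\mathbf u\|_{1,-1}+|a|+|\dot m|.$$
On the target, use $\|\cdot\|_{0,-2}$ together with the norm of $\mathbb R^2$.

**Proposition 10.** *For small $t$, the derivative $\mathbb L_t=D\mathcal F_t(0)$ is invertible, with inverse bounded independently of $t$.*

*Proof.* The index is zero by §5.3. So it suffices to exclude a sequence with $t\to0$, $\|\mathbf x_t\|=1$ and $\mathbb L_t\mathbf x_t\to0$. We pass to subsequences freely.

*The orbifold region.* On $M\setminus\Sigma$, the pair $(\mathbf u_t,\dot m_t)$ converges to a solution of the linearized system with $\mathbf u=O(r^{-1})$. Since $\Sigma$ has codimension six, the limit is a weak solution across $\Sigma$, and hence smooth. Lemma 7 and the first condition in (16) make it zero. In particular $\dot m_t\to0$.

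*The resolved region.* Rescale lengths by $t^{-1}$. Then $(t\mathbf u_t,a_t)$ converges on $\mathbb R\times Y$ to a solution as in Lemma 9. It is independent of $x$ by $\Gamma$-invariance. Odd elements of $\Gamma$ reverse $b$ and preserve $h^b$, so the limit has no $b$ component. The second condition in (16) removes the $h^b$ component. So the limit is zero, and $a_t\to0$.

*The neck.* The uniform Schauder estimate
$$\|\mathbf u\|_{1,-1}\le C\big(\|\mathbb L_t\mathbf x\|+|a|+|\dot m|+\sup\rho|\mathbf u|\big)$$
now provides points at which $\rho|\mathbf u_t|$ is bounded below. By the previous two steps, these points satisfy $\rho\to0$ and $\rho/t\to\infty$.

Rescaling there gives a nonzero solution of $\mathbb L_0\mathbf u=0$ on $\mathbb R\times(\mathbb C^3\setminus0)$. It is independent of $x$, with $|\mathbf u|\le Cr^{-1}$ and $|\nabla\mathbf u|\le Cr^{-2}$. A harmonic function on $\mathbb R^6\setminus0$ bounded by $Cr^{-1}$ or $Cr^{-2}$ vanishes. So Lemma 8 gives $\mathbf u=0$, a contradiction. ∎

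The error $\mathcal F_t(0)$ is supported in $\{r\le2r_t\}$. It is $O(1)$ there in scale-invariant Hölder norms, because $t^6r_t^{-7}=1$. Hence
$$\|\mathcal F_t(0)\|\le Cr_t^2=Ct^{12/7}.$$

The system is smooth in $\mathbf u$ and affine in $(\nabla\mathbf u,a\eta,\dot m)$. Also $|\mathbf u|\le Ct^{-1}\|\mathbf x\|$. So when $\|\mathbf x\|$ and $\|\mathbf x'\|$ are small compared with $t$, the nonlinear remainder $\mathcal N_t$ satisfies
$$\|\mathcal N_t(\mathbf x)-\mathcal N_t(\mathbf x')\|\le Ct^{-1}(\|\mathbf x\|+\|\mathbf x'\|)\,\|\mathbf x-\mathbf x'\|.$$
Since $t^{12/7}\ll t$, the contraction principle gives a zero of $\mathcal F_t$ with $\|\mathbf x\|\le Ct^{12/7}$.

In particular $|\mathbf u|\le Ct^{5/7}$, so $g$ is a metric and $\zeta$ has no zeros. The solution is smooth by elliptic regularity. By §5.2 it solves (5), and hence (1).

Its eigenvalue $m_t$ tends to $m\ne0$, so $H\ne0$. Elliptic estimates also give smooth convergence on compact sets as $t\to0$:

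- on $M\setminus\Sigma$, to the orbifold solution;
- after rescaling by $t^{-1}$, to $\mathbb R\times Y$ with $H=0$ and $f=0$.

## 7. The holonomy is $G_2$

By the Ambrose–Singer theorem, finitely many parallel translates of curvature endomorphisms of $Y$ span $\mathfrak{su}(3)$. So for small $t$, the holonomy algebra of $\nabla^+$ on $\hat M$ has dimension at least eight. The only such subalgebras of $\mathfrak g_2$ are $\mathfrak{su}(3)$ and $\mathfrak g_2$.

Suppose it is $\mathfrak{su}(3)$ along a sequence $t\to0$. Since $\hat M$ is simply connected, there is a parallel unit vector field $v$. The parallel spinors are spanned by $\epsilon$ and $v\cdot\epsilon$.

By (6), $\ker(\mathcal D^2-m_t^2)$ is spanned by the orthogonal spinors $\zeta$ and $v\cdot\zeta$. Since $\mathcal D$ is self-adjoint, $v\cdot\zeta$ is an eigenspinor, with eigenvalue $m_t'=\pm m_t$. Its $G_2$-form is $\varphi'=2v^\flat\wedge\iota_v\varphi-\varphi$. Therefore, at every point,
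$$m_t+m_t'=-\tfrac12\langle H,\varphi+\varphi'\rangle=-\langle\iota_vH,\iota_v\varphi\rangle. \tag{17}$$

On $M\setminus\Sigma$, a subsequence of the fields $v$ converges to a parallel unit field. This field has bounded derivative, so it extends across $\Sigma$ in the orbifold charts. There it is $\mathbb Z_3$-invariant, and hence equal to $\pm\xi$. Being parallel, it equals $\pm\xi$ everywhere.

On $M$ we have $\mathcal L_\xi\varphi=0$, so $\iota_\xi H\in\mathfrak g_2$ by (2). Thus the right side of (17) tends to zero. Since $m\ne0$, we get $m_t'=-m_t$ for small $t$.

Now subtract the equations (4) for $\varphi$ and $\varphi'$:
$$d\big(e^{-2f}(\varphi-\varphi')\big)=-4m_t\,e^{-2f}*(v^\flat\wedge\iota_v\varphi).$$
So $e^{-2f}*(v^\flat\wedge\iota_v\varphi)$ is exact, and it integrates to zero over an exceptional $\mathbb{CP}^2$.

After rescaling, however, $v$ subconverges to a parallel unit field on $\mathbb R\times Y$, which must be $\pm\partial_x$. The rescaled 4-form then converges to $\frac12\omega_Y^2$, where $\omega_Y$ is the Kähler form of $Y$. This has positive integral over $\mathbb{CP}^2$, a contradiction. Hence $\mathrm{Hol}(\nabla^+)=G_2$ for all small $t$.

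Finally, suppose the metrics were locally Riemannian products along a sequence $t\to0$. The parallel splittings would subconverge to the unique splitting of $\mathbb R\times Y$, so one factor would be one-dimensional. This is impossible on a compact simply connected manifold. Theorem A is proved. ∎
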